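\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{co}[te]{Corollary}
\newtheorem{lemme}[te]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem{ex}[te]{Example}
\theoremstyle{remark}
\newtheorem{rque}[te]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\PGL}{\mathrm{PGL}}

\title{Finitely generated sharply 3-transitive groups\\ and simple groups of every finite transitivity degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that infinite finitely generated sharply 3-transitive groups exist in every characteristic, and that in characteristic 2 such a group can be simple and have property (T). For each $k\geq 2$, we also construct a 2-generated simple group with property (T) which has exactly one 2-transitive action, this action being $k$-transitive but not $(k+1)$-transitive.
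\end{abstract}

\section{Introduction}

A group acts \emph{$k$-transitively} on a set $X$ with $|X|\geq k$ if it is transitive on $k$-tuples of distinct points, and \emph{sharply $k$-transitively} if, in addition, these tuples have trivial stabilizers. The basic example for $k=3$ is $\PGL_2(K)$ acting on the projective line over a commutative field $K$. In a sharply 3-transitive group, the stabilizer of a point is sharply 2-transitive on the remaining points. The group is \emph{split} if this stabilizer has a non-trivial abelian normal subgroup, and its \emph{characteristic} is that of the stabilizer. In particular, characteristic 2 means that no involution fixes two points.

Zassenhaus \cite{Zas} proved that the finite sharply 3-transitive groups are the groups $\PGL_2(\F_q)$ and one family of twisted forms. By a theorem of Tits \cite{Tits}, no infinite group is sharply $k$-transitive for $k\geq 4$. Following the discovery of non-split sharply 2-transitive groups by Rips, Segev and Tent \cite{RST}, Tent \cite{Tent} constructed non-split sharply 3-transitive groups of characteristic 2.

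The question of finite generation was taken up by Andr\'e and Guirardel \cite{AG}, who built finitely generated simple sharply 2-transitive groups with property (T). For $k=3$, finitely generated examples were found by de la Nuez Gonz\'alez and Sullivan \cite{NS}; see also Amelio and Andr\'e \cite{AA} for linear examples. These groups have characteristic 2, and are far from simple. On the classical side, $\PGL_2(K)$ is never finitely generated when $K$ is infinite. Two questions thus arise. Is there an infinite finitely generated sharply 3-transitive group in characteristic other than 2? Is there a simple one? We answer both.

\begin{te}\label{thm_char}
For every countable commutative field $K_0$, there is an infinite finitely generated sharply 3-transitive group which contains $\PGL_2(K_0)$ and has the same characteristic as $K_0$. The stabilizers of one point and of two points are also finitely generated.
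\end{te}

\begin{te}\label{thm_simple}
There is an infinite simple sharply 3-transitive group which is 2-generated and has property (T). It has characteristic 2 and is not split.
\end{te}

Sharply 3-transitive groups are coordinatized by the KT-fields of Kerby and Wefelscheid \cite{KW,Kerby}, and the multiplicative group of the KT-field is the stabilizer of two points. So Theorem \ref{thm_char} has the following consequence.

\begin{co}
In every characteristic, there is an infinite KT-field whose multiplicative group is finitely generated.
\end{co}

\begin{rque}
The groups of Theorem \ref{thm_char} are split. We have not been able to decide whether non-split sharply 3-transitive groups exist in characteristic other than 2, a question asked in \cite[\S 4.3]{Tent26}.
\end{rque}

We also consider what happens beyond $k=3$, where sharpness is no longer possible. The \emph{transitivity degree} of a group is the supremum of the integers $k$ for which it has a faithful $k$-transitive action. Hull and Osin \cite{HO} raised the problem of finding an infinite group whose transitivity degree is finite and greater than 3; see also Le Boudec and Matte Bon \cite{LM}. We are not aware of an earlier example. The difficulty is that all the actions of the group have to be controlled at once.

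\begin{te}\label{thm_degree}
For each $k\geq 2$, there is a torsion-free 2-generated simple group $G$ with property (T), acting on an infinite set $X$, such that:
\begin{enumerate}
\item the action is $k$-transitive, and non-trivial elements fix at most $k$ points;
\item every proper subgroup of $G$ is locally cyclic or preserves a non-empty set of at most $k$ points;
\item every 2-transitive action of $G$ is isomorphic to the action on $X$.
\end{enumerate}
The transitivity degree of $G$ is exactly $k$.
\end{te}

Theorem \ref{thm_char} has an elementary proof. It uses the classical method of twisting $\PGL_2(K)$ by field automorphisms \cite{Zas,KW}; the new point is the choice of the field and of the automorphisms. For Theorems \ref{thm_simple} and \ref{thm_degree}, we alternate HNN extensions, as in \cite{RST,Tent}, with small cancellation quotients, as in \cite{AG}. In \cite{AG} the set acted on is the set of involutions, so the group determines the action. This is not so here, and the point stabilizer has to be carried through the quotients. We do this with a theorem of Minasyan \cite{Min}. The idea of building a point stabilizer as a union of quasiconvex subgroups goes back to Chaynikov \cite{Cha}, and that of forcing subgroups to be the whole group to Ol'shanskii \cite{Ols}.

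\section{Finitely generated examples in every characteristic}

In this section, $\Phi$ denotes the free group on $a,b,c$.

\subsection{A regular affine action of a free group}

\begin{prop}\label{prop_cocycle}
There are a countable $\F_2$-vector space $V$, a linear action of $\Phi$ on $V$, and a bijection $\kappa:\Phi\to V$ such that $\kappa(gh)=\kappa(g)+g\kappa(h)$ for all $g,h\in\Phi$.
\end{prop}

In the terminology of \cite{Rump}, this makes $\Phi$ the multiplicative group of a brace with additive group $V$.

\begin{proof}
An \emph{approximation} consists of a finite $\F_2$-vector space $W$, a linear form $\varepsilon$ on $W$, and, for each $s\in\{a,b,c\}$, a linear isomorphism $s:D_s\to R_s$ between subspaces of $W$ which preserves $\varepsilon$. Its \emph{graph} has vertex set $W\setminus\{0\}$, and an edge from $w$ to $sw$ for each $s$ and each non-zero $w\in D_s$. We require this graph to be a forest; in particular it has no loops or multiple edges. We start from $W=\F_2e$, with $\varepsilon(e)=1$ and all the $D_s$ equal to $0$, and use two operations.

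\smallskip
\emph{Extending a map.} If $w\notin D_s$, add a new basis vector $u$, and put $sw=u$ and $\varepsilon(u)=\varepsilon(w)$. The new edges go from $w+d$ to $u+sd$, for $d\in D_s$. Each new vertex has degree at most 1. So the graph is still a forest, and distinct components are not merged. The map $s^{-1}$ is extended in the same way.

\smallskip
\emph{Joining two components.} Suppose that $\varepsilon(m)=1$ and that $m$ is not in the component of $e$. Let $N=|W|$. As the graph is a finite forest, the sequence $e,ae,a^2e,\dots$ stops at some $u_0\notin D_a$, and $m,bm,b^2m,\dots$ stops at some $v_0\notin D_b$. Using the first operation $2N$ times, add basis vectors $u_1,\dots,u_N$ and $v_1,\dots,v_N$ with $au_{j-1}=u_j$ and $bv_{j-1}=v_j$. Then extend $c$ by $cu_N=v_N$. This preserves $\varepsilon$, and adds the edges from $u_N+d$ to $v_N+cd$, for $d$ in the old domain $D_c\subset W$. We check that they create no cycle.

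The edge with $d=0$ joins the components of $e$ and $m$, which are distinct. Let $d\neq0$, and consider the graph just before $c$ is extended. A vector $u_i+w$, with $i\geq1$ and $w\in W$, lies in no domain or range of $b$ or $c$. It lies in the range of $a$ exactly when $w$ lies in the old range of $a$, and $u_N+d$ is not in the domain of $a$. The sequence $d,a^{-1}d,a^{-2}d,\dots$ of the old approximation has fewer than $N$ terms. Hence the component of $u_N+d$ is the path formed by the corresponding vectors $u_{N-j}+a^{-j}d$. This path contains exactly one endpoint of a new edge, namely $u_N+d$. So the new edges create no cycle.

\smallskip
Apply these operations countably many times, in such a way that every vector eventually lies in all the domains and ranges, and every vector $m$ with $\varepsilon(m)=1$ is eventually joined to $e$. The union is a vector space $M$ with a linear action of $\Phi$ preserving $\varepsilon$. Its graph is a forest, so $\Phi$ acts freely on $M\setminus\{0\}$, and the orbit of $e$ is $\varepsilon^{-1}(1)$. Take $V=\ker\varepsilon$ and $\kappa(g)=ge+e$.
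\end{proof}

\subsection{The field}

\begin{prop}\label{prop_field}
Let $K_0$ be a countable field. There are a field $K\supset K_0$, an action of $\Phi$ on $K$ by $K_0$-automorphisms, and a surjective $\Phi$-equivariant homomorphism $\pi:K^*\to V$, such that $\ker\pi$ contains $K_0^*$ and is generated, as a group, by a single $\Phi$-orbit.
\end{prop}

\begin{proof}
Take independent variables $x_v$ ($v\in V$) and $y_n$ ($n\in\Z$). Put $L=K_0(x_v : v\in V)$, $K=L(y_n : n\in\Z)$ and $L_n=L(y_m : m<n)$. For $f\in L^*$, let
\[\pi(f)=\sum_{v\in V}\mathrm{ord}_{x_v}(f)\,v,\]
where $\mathrm{ord}_{x_v}$ is the order of vanishing along $x_v=0$. Order the monomials in the $y_n$ lexicographically, higher indices being dominant. Taking leading coefficients defines a homomorphism $K^*\to L^*$, and composing with it extends $\pi$ to $K^*$. This map is onto, since $\pi(x_v)=v$, and
\begin{equation}\label{eq_top}
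\pi(f_0+f_1y_n+\dots+f_dy_n^d)=\pi(f_d)\qquad\text{for } f_i\in L_n,\ f_d\neq0.
\end{equation}

As $K$ is countable and is the increasing union of the $L_n$, we can list the elements of $\ker\pi$, with repetitions, as $z_0,z_1,\dots$ in such a way that $z_n\in L_n$. Define an automorphism $\alpha$ of $K$ inductively: it is the identity on $L_0$, and it is extended from $L_n$ to $L_{n+1}=L_n(y_n)$ by $\alpha(y_n)=z_ny_n$ for $n\geq0$. By \eqref{eq_top} and induction on $n$, we have $\pi\circ\alpha=\pi$.

Let $\sigma$ be the $L$-automorphism $y_n\mapsto y_{n+1}$; it also satisfies $\pi\circ\sigma=\pi$. For $s\in\{a,b,c\}$, let $\bar s$ be the $K_0$-automorphism which fixes each $y_n$ and sends $x_v$ to $x_{sv}$. Then $\pi\circ\bar s=s\circ\pi$. Let $a,b,c$ act on $K$ as $\sigma\bar a$, $\alpha\bar b$ and $\bar c$ respectively. This defines an action of the free group $\Phi$ for which $\pi$ is equivariant.

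The orbit of $y_0$ lies in $\ker\pi$. For $n\geq0$, it contains $a^ny_0=y_n$ and $ba^ny_0=z_ny_n$. It therefore generates $\ker\pi$.
\end{proof}

\subsection{The group}

\begin{proof}[Proof of Theorem \ref{thm_char}]
Since $V$ has exponent 2, the map $\pi$ kills squares, and $\pi(\det\gamma)$ is well defined for $\gamma\in\PGL_2(K)$. Let
\[G=\{(\gamma,g)\in\PGL_2(K)\rtimes\Phi \ | \ \pi(\det\gamma)=\kappa(g)\}.\]
The equivariance of $\pi$ and the cocycle identity show that $G$ is a subgroup. It acts on $K\cup\{\infty\}$ by $(\gamma,g)\cdot p=\gamma(gp)$, and $\Phi$ fixes $\infty$, $0$ and $1$. Given a triple of distinct points, exactly one $\gamma$ sends $(\infty,0,1)$ to it. As $\kappa$ is bijective, there is then exactly one $g$ with $(\gamma,g)\in G$. So $G$ is sharply 3-transitive.

The group $G$ contains $\PGL_2(K_0)$, as well as all the translations $p\mapsto p+\lambda$ with $\lambda\in K$. The translations form a regular abelian normal subgroup of the stabilizer of $\infty$. Hence $G$ is split and has the characteristic of $K_0$.

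The stabilizer $H$ of $\infty$ and $0$ consists of the pairs $(p\mapsto\lambda p,\ g)$ with $\pi(\lambda)=\kappa(g)$. It maps onto $\Phi$ because $\pi$ is onto. The kernel is $\ker\pi$, on which $H$ acts by conjugation through the given action of $\Phi$. By Proposition \ref{prop_field}, $H$ is generated by lifts of $a,b,c$ and one further element.

Finally, $H$ is transitive on $K^*$, so the stabilizer of $\infty$ is generated by $H$ and $p\mapsto p+1$. This stabilizer is a maximal subgroup, so together with $p\mapsto-1/p$ it generates $G$.
\end{proof}

\section{The classes $\cS$ and $\cD_k$}

\subsection{Definitions}

We consider triples $(G,X,F_0)$ such that:
\begin{itemize}
\item $G$ is a non-elementary hyperbolic group with no non-trivial finite normal subgroup;
\item $G$ acts transitively on the infinite set $X$, with quasiconvex point stabilizers;
\item $F_0\subset X$ has $k$ elements, and its setwise stabilizer induces $\Sym(F_0)$ on it.
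\end{itemize}
We fix a point $\infty\in F_0$ and denote its stabilizer by $B$.

\begin{de}
Such a triple belongs to the class $\cS$ if $k=3$ and:
\begin{enumerate}
\item non-trivial elements of $G$ fix at most two points, elements of order 2 fix at most one, and elements of order 3 fix none;
\item finite subgroups of $B$ have order at most 2.
\end{enumerate}
It belongs to the class $\cD_k$, where $k\geq2$, if $G$ is torsion-free and, for every $g\neq1$, the set $\Fix(g)$ has fewer than $k$ points or is a translate of $F_0$.
\end{de}

In both classes, a non-trivial element fixes at most $k$ points. A \emph{morphism} of triples is a homomorphism together with an equivariant map which sends $\infty$ to $\infty$ and $F_0$ bijectively to $F_0$, and such that the homomorphism is injective on $B$.

\begin{de}
A subgroup $H\subset G$ is \emph{suitable} if it is non-elementary, normalizes no non-trivial finite subgroup of $G$, and has no finite orbit in $X$.
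\end{de}

Recall that a non-elementary subgroup $H$ of a hyperbolic group normalizes a unique maximal finite subgroup $E(H)$ \cite{Ols}.

\begin{lemme}\label{lem_normal}
If $(G,X,F_0)$ belongs to $\cS$ or $\cD_k$, every non-trivial normal subgroup $M$ of $G$ is suitable.
\end{lemme}

\begin{proof}
The subgroup $M$ is infinite and normal, hence non-elementary. The finite group $E(M)$ is normal in $G$, hence trivial. If one $M$-orbit were finite, all of them would be. An element of infinite order of $M$ would then have a non-trivial power fixing $k+1$ points, which is impossible.
\end{proof}

\begin{ex}\label{ex_seed}
Let $\Gamma$ be a 2-generated non-elementary torsion-free hyperbolic group with property (T). As recalled in \cite{AG}, one can take a common quotient of a free group of rank 2 and a torsion-free cocompact lattice in $\mathrm{Sp}(2,1)$.

Let $F_0$ be a set with $k$ elements. Let $\Lambda$ be either $\Sym(F_0)$, with $k=3$, or a free group of rank 2 acting on $F_0$ through a surjection onto $\Sym(F_0)$. Put $G=\Lambda*\Gamma$ and $X=G\times_\Lambda F_0$. Thus $X$ is a disjoint union of copies of $F_0$ indexed by $G/\Lambda$.

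The group $B$ has finite index in the free factor $\Lambda$, so it is quasiconvex. Since $\Lambda$ is malnormal, the fixed points of a non-trivial element all lie in a single copy of $F_0$. It follows that $(G,X,F_0)$ belongs to $\cS$ in the first case and to $\cD_k$ in the second. The subgroup $\Gamma$ acts freely on $X$ and is suitable.
\end{ex}

\subsection{HNN extensions}

\begin{prop}\label{prop_HNN}
Let $(G,X,F_0)$ belong to $\cS$ or $\cD_k$, and let $F\subset X$ be a set of $k$ points which is not a translate of $F_0$. There is an injective morphism to a triple $(G',X',F_0)$ of the same class, such that $F$ is a $G'$-translate of $F_0$ and $G$ is a suitable subgroup of $G'$.
\end{prop}

\begin{proof}
Let $S$ be the setwise stabilizer of $F$, and choose a bijection $f:F\to F_0$. In the class $\cD_k$, the group $S$ is trivial: otherwise, some non-trivial element would fix $F$ pointwise. In the class $\cS$, the group $S$ acts faithfully on $F$, and the stabilizer of $F_0$ is $\Sym(F_0)$. In both cases, $S$ is finite and there is an embedding $\psi$ of $S$ in the stabilizer of $F_0$ such that $f(sy)=\psi(s)f(y)$ for $s\in S$ and $y\in F$. Define
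\[G'=\langle G,t \ | \ tst^{-1}=\psi(s),\ s\in S\rangle.\]
This group is hyperbolic, and it is torsion-free if $G$ is. Let $T$ be its Bass--Serre tree, and $v_0$ the vertex with stabilizer $G$.

\smallskip
\emph{The set $X'$.} Let $X'$ be the quotient of $G'\times_GX$ by the identifications $(g,y)\sim(gt^{-1},f(y))$, for $g\in G'$ and $y\in F$. The group $G'$ acts transitively on $X'$, and $tF=F_0$.

Equivalently, $X'$ is obtained by taking a copy $X_v$ of $X$ for each vertex $v$ of $T$, and gluing adjacent copies along a set $F_e$ of $k$ points for each edge $e$. Since $T$ is a tree and the gluing maps are injective, each $X_v$ embeds in $X'$. Moreover, for $x\in X'$, the vertices $v$ with $x\in X_v$ span a subtree $T_x$, whose edges are the edges $e$ with $x\in F_e$.

The edges at $v_0$ are of two kinds. The edges $gS$, for $g\in G$, carry the sets $gF$, and the edges $gtS$ carry the sets $gF_0$. As $S$ is the full stabilizer of $F$ and $F$ is not a translate of $F_0$, the set carried by an edge of the first kind is carried by no other edge at $v_0$. Every edge is of the first kind at one of its two endpoints. Therefore:
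\begin{equation}\label{eq_line}
\text{there is no line in $T$ along which $F_e$ is constant.}
\end{equation}

\emph{Fixed points.} Let $g\in G'$ be non-trivial. If $g$ fixes $x$, it preserves $T_x$. Suppose first that $g$ is hyperbolic in $T$. Then $T_x$ contains the axis of $g$ for each fixed point $x$. By \eqref{eq_line}, $g$ has fewer than $k$ fixed points, and it has infinite order.

If $g$ is elliptic, every $g$-invariant subtree contains a vertex fixed by $g$. So each fixed point of $g$ lies in $X_v$ for some vertex $v$ fixed by $g$. If $g$ fixes only one vertex, the required conditions on $\Fix(g)$ follow from those in $(G,X,F_0)$.

Otherwise $g$ fixes an edge. We are then in the class $\cS$, the order of $g$ is 2 or 3, and $g$ acts non-trivially on $F_e$ for each edge $e$ that it fixes. If the order is 3, then $g$ has no fixed point in any $X_v$ that it preserves, hence none in $X'$. If the order is 2, then $g$ fixes one point in each such $F_e$, and at most one point in each $X_v$ that it preserves. As the subtree fixed by $g$ is connected, all these points coincide, and $g$ has a single fixed point.

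\smallskip
\emph{The stabilizer $B'$ of $\infty$.} The group $B'$ acts on $T_\infty$. It is transitive on the vertices because $G$ is transitive on $X$, and the stabilizer of $v_0$ is $B$. In particular, every finite subgroup of $B'$ is conjugate into $B$. The edges of $T_\infty$ at $v_0$ fall into at most $2k$ orbits under $B$. So there is a finite set $\Sigma\subset B'$ such that each neighbour of $v_0$ in $T_\infty$ lies in $B\Sigma v_0$.

Let $g\in B'$ and $n=d(v_0,gv_0)$. Following the geodesic from $v_0$ to $gv_0$, we can write
\[g=b_0\sigma_1b_1\cdots\sigma_nb_n,\qquad b_i\in B,\ \sigma_i\in\Sigma.\]
Each element of $\Sigma$ lies in $Gt^{\pm1}G$. Substituting gives a reduced form $g=g_0t^{\pm1}g_1\cdots t^{\pm1}g_n$ in which $|g_i|_G-|b_i|_G$ is uniformly bounded.

Generate $G'$ by $t$ and a finite generating set of $G$ which contains $S\cup\psi(S)$. A geodesic word for $g$ is then a reduced form. By the normal form theorem, its syllables differ from the $g_i$ by left and right multiplication by elements of $S\cup\psi(S)$. Hence $|g|_{G'}\geq n$ and $|g|_{G'}\geq\sum|g_i|_G-2(n+1)$. Thus $n+\sum|b_i|_G$ is bounded by a linear function of $|g|_{G'}$. Since $B$ is finitely generated and undistorted in $G$, the group $B'$ is finitely generated and undistorted in $G'$, that is, quasiconvex.

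\smallskip
\emph{Suitability.} An element of infinite order of $G$ fixes no vertex of $T$ other than $v_0$, so every non-empty subtree invariant under such an element contains $v_0$. If $G$ normalizes a finite subgroup of $G'$, apply this to the subtree fixed by that subgroup: the subgroup lies in $G$, and so it is trivial. In particular $G'$ has no non-trivial finite normal subgroup. If $x\in X'$ has a finite $G$-orbit, apply it to $T_x$: we get $x\in X$, which is absurd since $X$ is an infinite orbit.
\end{proof}

\subsection{Small cancellation quotients}

A subset $Q$ of a group $G$ is \emph{small relative to} a subgroup $H$ if $H$ is not contained in $P_1Q^{-1}QP_2$ for any finite subsets $P_1,P_2\subset G$. We use the following special case of \cite[Theorem 1]{Min}. The assumptions on $H$ make it a $G$-subgroup in the sense of \cite{Ols}.

\begin{te}[Minasyan]\label{thm_Min}
Let $G$ be a hyperbolic group, and $H\subset G$ a non-elementary subgroup which normalizes no non-trivial finite subgroup of $G$. Let $Q\subset G$ be a quasiconvex subset which is small relative to $H$. Then there is an epimorphism $\phi:G\to\bar G$ such that:
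\begin{enumerate}
\item $\bar G$ is non-elementary hyperbolic, has no non-trivial finite normal subgroup, and is torsion-free if $G$ is;
\item $\phi(H)=\bar G$;
\item $\phi$ is injective on $Q$, and sends quasiconvex subsets of $Q$ to quasiconvex subsets of $\bar G$;
\item two elements of $Q$ are conjugate in $G$ if their images are conjugate in $\bar G$;
\item for each $q\in Q$, the centralizer of $\phi(q)$ is the image of the centralizer of $q$.
\end{enumerate}
\end{te}

The last two assertions are what prevents the quotient from creating fixed points.

\begin{prop}\label{prop_quotient}
Let $(G,X,F_0)$ belong to $\cS$ or $\cD_k$, and let $H\subset G$ be suitable. There is a morphism to a triple $(\bar G,\bar X,F_0)$ of the same class which maps $H$ onto $\bar G$.
\end{prop}

\begin{proof}
Choose $g_0,\dots,g_k\in G$ such that the points $g_i\infty$ are distinct and include those of $F_0$. The set $Q=B\cup\{g_i^{-1}g_j \ | \ 0\leq i,j\leq k\}$ is quasiconvex.

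Any set $P_1Q^{-1}QP_2$ with $P_1,P_2$ finite is covered by finitely many cosets of conjugates of $B$. If it contained $H$, Neumann's lemma \cite{Neu} would give a conjugate of $B$ meeting $H$ in a subgroup of finite index of $H$. Then $H$ would have a finite orbit in $X$. So $Q$ is small relative to $H$.

Let $\phi:G\to\bar G$ be given by Theorem \ref{thm_Min}. Put $\bar X=\bar G/\phi(B)$, and let $p:X\to\bar X$ be the natural map. The subgroup $\phi(B)$ is quasiconvex and isomorphic to $B$. As $\phi$ is injective on $Q$, the points $p(g_i\infty)$ are distinct, and we can identify $F_0$ with its image.

We claim that for every $b\in B$,
\begin{equation}\label{eq_fix}
\Fix(\phi(b))=p(\Fix(b)).
\end{equation}
Suppose that $\phi(b)$ fixes $\bar g\infty$, so that $\bar g^{-1}\phi(b)\bar g=\phi(b')$ for some $b'\in B$. By Assertion 4, $b'=g^{-1}bg$ for some $g\in G$. Then $\bar g\phi(g)^{-1}$ centralizes $\phi(b)$, so by Assertion 5 it equals $\phi(z)$ for some $z$ centralizing $b$. Now $(zg)^{-1}b(zg)=b'\in B$. Hence $b$ fixes $zg\infty$, and $p(zg\infty)=\bar g\infty$. The other inclusion is clear.

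Every element of $\bar G$ which has a fixed point is conjugate to some $\phi(b)$, and $\phi(b)$ has the same order as $b$. So \eqref{eq_fix} transfers the conditions on fixed points from $X$ to $\bar X$. Finally, $\bar X$ is infinite: otherwise a non-trivial element would fix all of its points, and there are at least $k+1$ of them.
\end{proof}

\section{Passing to the limit}

\subsection{Construction}

Fix one of the classes $\cS$ and $\cD_k$. Start with the triple of Example \ref{ex_seed} in this class, and apply Proposition \ref{prop_quotient} with $H=\Gamma$. We obtain a triple $(G_0,X_0,F_0)$ in which $G_0$ is a quotient of $\Gamma$. We construct a chain of morphisms
\[(G_0,X_0,F_0)\to(G_1,X_1,F_0)\to(G_2,X_2,F_0)\to\cdots\]
within the class, in which the maps $G_n\to G_{n+1}$, and therefore the maps $X_n\to X_{n+1}$, are onto.

Enumerate in a single sequence the $k$-element subsets of $X_0$, the elements of $G_0$ and, in the case of $\cD_k$, the finite subsets of $G_0$. At step $n$, consider the image in $(G_n,X_n)$ of the $n$-th item, and proceed as follows.
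\begin{enumerate}
\item If it is a set of $k$ points which is not a translate of $F_0$, apply Proposition \ref{prop_HNN}. Then apply Proposition \ref{prop_quotient} to the resulting triple with $H=G_n$.
\item If it is a non-trivial element, apply Proposition \ref{prop_quotient} to its normal closure, which is suitable by Lemma \ref{lem_normal}.
\item If it is a finite subset generating a non-cyclic subgroup $H$ with no finite orbit in $X_n$, apply Proposition \ref{prop_quotient} to $H$. This subgroup is suitable, since in this case $G_n$ is torsion-free and hyperbolic.
\end{enumerate}
In all other cases, leave the triple unchanged. Let $G$ and $X$ be the direct limits of the groups $G_n$ and of the sets $X_n$. An equality which holds in the limit holds at some finite stage, and objects which are distinct in the limit are distinct at every stage.

\begin{prop}\label{prop_limit}
The group $G$ is infinite, simple and 2-generated, and has property (T). The set $X$ is infinite, and $G$ acts $k$-transitively on it.
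\end{prop}

\begin{proof}
As a quotient of $\Gamma$, the group $G$ is 2-generated and has property (T). If it were finite, it would be finitely presented, hence equal to some $G_n$, whereas these groups are infinite.

A non-trivial element of $G$ is non-trivial at every stage. By operation 2, it normally generates some $G_n$, hence $G$. So $G$ is simple.

The points of $F_0$ remain distinct in $X$, and their setwise stabilizer induces $\Sym(F_0)$. By operation 1, every set of $k$ points of $X$ is a translate of $F_0$. So the action is $k$-transitive. It is non-trivial, hence faithful, and $X$ is therefore infinite.
\end{proof}

\subsection{The sharply 3-transitive case}

\begin{proof}[Proof of Theorem \ref{thm_simple}]
Perform the construction in the class $\cS$. An element of $G$ fixing three distinct points does so at some finite stage, so it is trivial. By Proposition \ref{prop_limit}, $G$ is thus sharply 3-transitive. For the same reason, an involution of $G$ fixes at most one point, so the characteristic is 2.

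The stabilizer of $\infty$ in $G$ is the increasing union of its stabilizers in the groups $G_n$, since morphisms are injective on point stabilizers. So its finite subgroups have order at most 2. On the other hand, an infinite split sharply 2-transitive group of characteristic 2 contains an infinite elementary abelian 2-group, namely its regular normal subgroup. Hence $G$ is not split.
\end{proof}

\subsection{Prescribing the transitivity degree}

\begin{proof}[Proof of Theorem \ref{thm_degree}]
Perform the construction in the class $\cD_k$. The group $G$ is torsion-free and its non-trivial elements fix at most $k$ points, since these properties hold at every stage. Together with Proposition \ref{prop_limit}, this gives Assertion 1.

By operation 3, every finitely generated subgroup of $G$ is cyclic, has a finite orbit in $X$, or is equal to $G$. Let $M$ be a proper subgroup which is not locally cyclic. For each non-cyclic finitely generated subgroup $H\subset M$, let $P_H$ be the union of the finite orbits of $H$. This set is non-empty. It has at most $k$ points, for otherwise a non-trivial element of $H$ would have a non-trivial power fixing $k+1$ points. Choose $H$ with $|P_H|$ minimal. For every finitely generated $H'$ with $H\subset H'\subset M$, we have $P_{H'}\subset P_H$, hence equality. So $P_H$ is invariant under $M$, which proves Assertion 2.

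Now let $G$ act 2-transitively on a set $Y$. The action is faithful because $G$ is simple, and the stabilizer $M$ of a point $y$ is a maximal subgroup. If $M$ were locally cyclic, it would be abelian and would act regularly on $Y\setminus\{y\}$. Then $G$ would be sharply 2-transitive, and an element exchanging two points would be an involution. This is impossible.

By Assertion 2 and maximality, $M$ is therefore the stabilizer of a set $P\subset X$ with $1\leq|P|\leq k$. Since $G$ is $k$-transitive on $X$, we can identify $Y$ with the set of all subsets of $X$ of size $|P|$. If $|P|\geq2$, some pairs of distinct such subsets are disjoint and others are not, which contradicts 2-transitivity. So $|P|=1$, and Assertion 3 follows.

It remains to see that $G$ is not $(k+1)$-transitive on $X$. If it were, some element would act as a transposition on a set of $k+1$ points. Its square would be trivial by Assertion 1, whereas $G$ is torsion-free. In view of Assertion 3, the transitivity degree of $G$ is exactly $k$.
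\end{proof}

\end{document}
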